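\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mG}{\mathbb{G}_m}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\slope}{slope}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
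\numberwithin{equation}{section}

\begin{document}

\title{Integral points and the limits of the Subspace Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levin conjectured that the complement of $2n+1$ ample divisors in general position on a projective variety of dimension $n$ is arithmetically hyperbolic. Schmidt's Subspace Theorem is known to prove this for $2n^2$ divisors. We formalize the Subspace Theorem method and determine the number of divisors that it needs, up to a factor of order $\sqrt{\log n}$. It succeeds for $10n^{3/2}$ divisors. For large $n$ it can fail for $n^{3/2}/(20\sqrt{\log n})$ divisors, even if all linear systems on all birational models of all \'etale covers are allowed. In particular, it cannot prove Levin's conjecture or any other linear bound.
\end{abstract}

\maketitle

\section{\bf Introduction}

This paper determines how far Schmidt's Subspace Theorem can go toward a higher-dimensional form of Siegel's theorem.

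By Siegel's theorem, an affine curve with at least three points at infinity has finitely many integral points. Corvaja and Zannier \cite{CZ02} derived this from the Subspace Theorem and carried their method over to surfaces \cite{CZ04}. Levin then proposed the following generalization; see \cite[Conjecture 5.4A]{Lev09} and, for this formulation, \cite[Conjecture 1.2]{HL20}. Let $D=D_1+\dots+D_q$ be a sum of ample divisors in general position on a projective variety $X$ of dimension $n$ over a number field. Then $X\setminus D$ should be arithmetically hyperbolic as soon as $q\ge 2n+1$.

Levin proved this for smooth surfaces. For $n\ge2$, Autissier \cite{Aut11} showed that integral points are not Zariski dense when $q\ge 2n$ and $X$ is Cohen--Macaulay. Finiteness is harder, because one must treat every subvariety of $X$, and on a subvariety the $D_i$ may share components. The published bound in terms of $n$ alone is $q\ge 2n^2$ \cite{Lev09}, \cite[Theorem 1.4]{HL20}.

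Through the Chevalley--Weil theorem, such results also apply to irreducible divisors. Achenjang and Morrow \cite{AM} used the bound $2n^2$ to find irreducible ample divisors with arithmetically hyperbolic complement on varieties with infinite \'etale fundamental group, and noted that their divisors are never normal. Their question on the existence of such irreducible divisors on other varieties has since been answered by Chen, Garcia-Fritz, Mathur and Pasten \cite{CGMP}. What has remained unclear is the reach of the underlying method.

\begin{question}\label{question}
How many ample divisors does the Subspace Theorem, combined with \'etale covers, need in order to prove finiteness? Can it prove Levin's conjecture?
\end{question}

\subsection*{Main contributions}
The method runs as follows. One supposes that integral points are dense on a subvariety $Y$, passes to an \'etale cover and a birational model, applies the Subspace Theorem to some linear systems, and shows that the resulting inequalities between local and global heights are inconsistent. We call a simultaneous solution of \emph{all} these inequalities a \emph{virtual integral point} (Definition~\ref{def:virtual}). A dense set of integral points gives a virtual one, and we say that the method succeeds on $Y$ when there is no virtual one. For instance, a virtual integral point cannot exist if the boundary is large in the sense of \cite{Lev09}, or has Nevanlinna constant less than $1$ in the sense of Ru and Vojta \cite{RV20}.

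Our main theorem gives a negative answer to the second part of Question~\ref{question}.

\begin{thmx}\label{thmA}
For every sufficiently large $n$ there are a number field $F$, a smooth projective $F$-variety $X$ of dimension $n$, a sum $D=D_1+\dots+D_q$ of ample effective divisors in general position with
\[
q\ge \frac{n^{3/2}}{20\sqrt{\log n}},
\]
and a smooth subvariety $Y\not\subset D$ of positive dimension, with the following properties. The variety $Y\setminus D$ is simply connected, and $(Y,D|_Y)$ has a virtual integral point over every finite extension of $F$.
\end{thmx}

Since $Y\setminus D$ is simply connected, \'etale covers give nothing further. A much shorter argument shows that the exponent $3/2$ is the right one.

\begin{thmx}\label{thmB}
Let $Y$ be a normal projective variety of dimension $k\ge1$ over a number field. Let $D_1,\dots,D_q$ be ample effective Cartier divisors on $Y$, at most $m$ of which pass through any point. If $(Y,\sum D_i)$ has a virtual integral point, then $q<10m\sqrt{k}$. Consequently, the complement of $q\ge 10n^{3/2}$ ample divisors in general position on a projective variety of dimension $n$ is arithmetically hyperbolic.
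\end{thmx}

We also record that the non-normality observed in \cite{AM} is forced by the method.

\begin{thmx}\label{thmC}
Let $D$ be a normal ample divisor on a smooth projective $\Qb$-variety $X$ of dimension at least $2$. Let $\varphi\colon X'\to X$ be a finite morphism from a normal variety which is \'etale over $X\setminus D$. Then $(X',\varphi^*D)$ has a virtual integral point.
\end{thmx}

The proof of Theorem~\ref{thmA} rests on a geometric criterion (Proposition~\ref{prop:criterion}). A virtual integral point exists if there are finitely many valuations at infinity such that a regular function can vanish at one of them only by having a far larger pole at another. We construct such valuations on a fiber product of $r$ rational varieties over a line. Each factor carries two fibrations in curves on which the map to the line has exponentially different degrees, and comparing the two product formulas gives the criterion. The fiber product keeps the $r$ valuations away from one another. Two finite covers then supply many ample divisors, few of which pass through any one point.

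Several ingredients have known sources. Virtual integral points are a variant of the globally valued fields of Ben Yaacov and Hrushovski, and the criterion uses the theory of semistability of Faltings and W\"ustholz \cite{FW94}. The triangular system \eqref{eq:xy} is of the kind used by Masser and Philippon, and by Koll\'ar, to give lower bounds in the effective Nullstellensatz. Covers defined by the roots of a polynomial appear in work of Zannier \cite{Zan05}. The proof of Theorem~\ref{thmB} adapts the choice of weights of Levin and Autissier and the usual proof of Siu's bigness criterion.

\subsection*{Organization}
Section~\ref{sec:prelim} defines virtual integral points and proves the criterion for their existence. Section~\ref{sec:A} proves Theorem~\ref{thmA}, and Section~\ref{sec:BC} proves Theorems~\ref{thmB} and~\ref{thmC}.

\section{\bf Conventions and Preliminaries}\label{sec:prelim}

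\subsection*{Fields and algebraic geometry}
We fix $\Qb\subset\mathbb{C}$. Varieties are geometrically integral, and $\pi_1$ denotes the topological fundamental group. Divisors on an $n$-fold are in \emph{general position} if any $j\le n+1$ of them meet in dimension at most $n-j$, where $\dim\emptyset=-1$. A family of divisors has \emph{overlap at most $m$} if no point lies on more than $m$ of them. A \emph{model} of $X$ is a normal projective variety with a birational morphism to $X$.

Valuations on function fields are real-valued and trivial on constants. For a Cartier divisor $B$ on a model, $v(B)$ is the value of a local equation of $B$ at the center of $v$. For a section $\sigma$ of a line bundle we put $v(\sigma)=v(\dv\sigma)$.

We use the following case of the Lefschetz theorem of Goresky and MacPherson \cite[Part II, \S1.1]{GM88}.

\begin{theorem}\label{thm:GM}
Let $W$ be a smooth connected complex variety and $W\to\mP^N$ a morphism, not necessarily proper, whose fibers have dimension at most $\dim W-3$. Then the preimage $W'$ of a general hyperplane is smooth and connected, and $\pi_1(W')\cong\pi_1(W)$.
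\end{theorem}

\subsection*{Virtual integral points}
For Weil functions $\lambda_{D,v}$ and $(D,S)$-integral points see \cite{Voj87}. The variety $X\setminus D$ is \emph{arithmetically hyperbolic} if all sets of $(D,S)$-integral points are finite, over every number field of definition and for every $S$.

Let $X$ be a normal projective variety of positive dimension over a field $F\subset\Qb$, and let $D$ be an effective Cartier divisor. Let $\Lambda$ be the direct limit of the Picard groups of the models of $X$.

\begin{definition}\label{def:virtual}
A \emph{virtual integral point} of $(X,D)$ consists of a homomorphism $h\colon\Lambda\to\mR$ and finitely many valuations $v_1,\dots,v_r$ of $F(X)$ such that:
\begin{itemize}
\item[(V1)] $h(A)>0$ for every ample divisor $A$ on $X$;
\item[(V2)] $h(B)=\sum_s v_s(B)$ for every Cartier divisor $B$ on a model which is supported over $D$;
\item[(V3)] for every line bundle $L$ on a model, every nonzero subspace $V\subset H^0(L)$ and all bases $\mathcal{B}_1,\dots,\mathcal{B}_r$ of $V$,
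\[
\sum_{s=1}^r\sum_{\sigma\in\mathcal{B}_s}v_s(\sigma)\le(\dim V)\,h(L).
\]
\end{itemize}
\end{definition}

Here $h$ plays the role of the height and the $v_s$ that of the Weil functions at the places of $S$. Condition (V2) is integrality and (V3) is the Subspace Theorem. By (V3), $h$ is nonnegative on effective classes. A virtual integral point over $\Qb$ restricts to one over every number field over which $(X,D)$ is defined.

\begin{prop}\label{prop:dense}
If $F$ is a number field and $X(F)$ contains a Zariski dense set of $(D,S)$-integral points, then $(X,D)$ has a virtual integral point.
\end{prop}

\begin{proof}
Choose a sequence $P_j$ in this set which eventually leaves each of the countably many proper closed subsets of $X$. Fix an ample $A$. By Northcott's theorem, $h_A(P_j)\to\infty$. Taking limits along a nonprincipal ultrafilter, put
\[
h(L)=\lim\frac{h_L(P_j)}{h_A(P_j)},\qquad v_s(f)=\lim\frac{-\log\|f(P_j)\|_s}{h_A(P_j)}\quad(s\in S).
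\]
These limits are finite because $A$ is big on every model. Each $v_s$ is a valuation, and $v_s(B)=\lim\lambda_{B,s}(P_j)/h_A(P_j)$. Condition (V1) is clear. If $B$ is supported over $D$, then $\pm B$ are bounded by a multiple of the pullback of $D$. So $\sum_{s\notin S}\lambda_{B,s}(P_j)$ is bounded, which gives (V2). For (V3), pass to a model on which $V$ is the sum of a fixed divisor $E$ and a base point free system. Apply Schmidt's theorem to the morphism defined by the latter, and use $\sum_{s\in S}\lambda_{E,s}\le h_E+O(1)$.
\end{proof}

\subsection*{A criterion for existence}
Given valuations $v_1,\dots,v_r$, we write
\[
M(f)=\max_s\bigl(-v_s(f)\bigr).
\]
We consider two properties of a subring $R$ of a function field.
\begin{itemize}
\item[(I$_\eps$)] $v_s(f)\le\eps M(f)$ for all $s$ and all nonzero $f\in R$.
\item[(II)] For each valuation $u$ there is a constant $C_u\ge0$ with $u(f)\ge-C_uM(f)$ for all nonzero $f\in R$.
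\end{itemize}
We always have $0\le\eps<1$, so (I$_\eps$) implies $M(f)\ge0$.

\begin{prop}\label{prop:criterion}
Let $X$ be a normal projective $\Qb$-variety of dimension $k\ge1$ and $D$ an ample effective Cartier divisor. Let $v_1,\dots,v_r$ be divisorial valuations with $v_s(D)>0$. If $\cO(X\setminus D)$ satisfies {\rm(I$_\eps$)} with $\eps\le 1/(r(k+1))$, then $(X,D)$ has a virtual integral point.
\end{prop}

\begin{proof}
The $v_s$ define $r$ filtrations on any nonzero finite-dimensional space $V$ of functions or sections. Let $\mu_s(V)$ be the average of $v_s$ over a basis adapted to the $s$-th filtration. This is the largest average of $v_s$ over a basis. Put $\slope(V)=\sum_s\mu_s(V)$. A multifiltered space is \emph{semistable} if no subspace has larger slope, or equivalently if no quotient has smaller slope. In characteristic zero, tensor products of semistable spaces are semistable \cite[Theorem 4.1]{FW94}. Hence for semistable $V_1,\dots,V_n$ the span of the products satisfies
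\begin{equation}\label{eq:tensor}
\slope(V_1\cdots V_n)\ge\slope(V_1)+\dots+\slope(V_n).
\end{equation}

We claim that $\slope(V)\le0$ for every $V\subset\cO(X\setminus D)$. Passing to a subspace of maximal slope, we may assume that $V$ is semistable. Let $M_V$ be the maximum of $M$ on $V\setminus0$. Refine $v_s$ to a valuation with values in $\mZ^k$ by means of a flag. By \cite[\S\S1--2]{KK12}, its values on $V^n\setminus 0$, divided by $n$, equidistribute in a convex body of dimension at most $k$. So $\mu_s(V^n)/n$ tends to the value at the barycenter of the linear function corresponding to $v_s$. By (I$_\eps$), this function is at most $\eps M_V$ on the body. For at least one $s$ its minimum is $-M_V$. On a convex body of dimension at most $k$, a linear function is at most $(\min+k\max)/(k+1)$ at the barycenter. Using \eqref{eq:tensor}, we get
\[
\slope(V)\le\lim_n\frac{\slope(V^n)}{n}\le r\eps M_V-\frac{M_V}{k+1}\le0.
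\]

For $L\in\Lambda$ let $\phi(L)$ be the largest slope of a nonzero subspace of $H^0(L)$, with $\phi(L)=-\infty$ if there is none. By \eqref{eq:tensor}, $\phi$ is superadditive. For a divisor $B$ supported over $D$ put $\ell(B)=\sum_sv_s(B)$. Sections of $B$ are functions on $X\setminus D$, so the claim gives $\phi(B)\le\ell(B)$. Define
\[
p(L)=\inf_{n\ge1,\ B}\frac{\ell(B)-\phi(B-nL)}{n},
\]
where $B$ runs over the divisors supported over $D$. Since $D$ is big on every model, $p(L)<\infty$. If $B'$ is supported over $D$ and $B'+L$ is effective, then
\[
\phi(B-nL)\le\phi(B+nB')\le\ell(B)+n\ell(B'),
\]
so $p(L)>-\infty$. Superadditivity of $\phi$ shows that $p$ is subadditive and positively homogeneous. By the Hahn--Banach theorem there is a homomorphism $h\le p$ on $\Lambda$. From $p(\pm B)\le\ell(\pm B)$ we get (V2). From $p(-L)\le-\phi(L)$ we get $h\ge\phi$, which is (V3). Finally $h(D)>0$, and $h$ is nonnegative on effective classes, which gives (V1).
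\end{proof}

\section{\bf Proof of Theorem~\ref{thmA}}\label{sec:A}

We work over $\Qb$. Fix an integer $r\ge20$ and put
\[
c=\lceil5r\log r\rceil+1,\qquad k=rc+1,\qquad q=r^2c,\qquad\rho=\Bigl(\frac r{r-1}\Bigr)^{c-1},\qquad\eps_0=\frac{r-1}{\rho}.
\]
Then $\rho\ge r^5$ and $k+1<r^3$, so
\begin{equation}\label{eq:eps}
\eps_0<\frac1{r(k+1)}.
\end{equation}

\subsection*{The valuations}
Let $K$ be the field of rational functions in the $k$ variables $\beta$, $w_g$ and $z_{g,l}$, where $1\le g\le r$ and $2\le l\le c$. Put $z_{g,1}=\beta-g$ and $z_{g,c+1}=0$. For $1\le l\le c$ define
\begin{equation}\label{eq:xy}
y_{g,l}=z_{g,l}^{\,r-1}+z_{g,l+1}^{\,r},\qquad x_{g,l}=w_gy_{g,l},\qquad x_{g,0}=w_g.
\end{equation}
Let $R$ be the integral closure in $K$ of the $\Qb$-algebra generated by all the $x_{g,l}$ with $0\le l\le c$. We drop the index $g$ when it is fixed.

Descending induction on $l$ shows that the $z_l$ are integral over $\Qb[y_1,\dots,y_c]$, and gives the following for any valuation $u$.
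\begin{itemize}
\item[(a)] If $u(y_l)>0$ for all $l$, then $u(z_l)>0$ for all $l$.
\item[(b)] If $u(y_l)=(r-1)e>0$ for all $l$, then $u(z_l)=e$ for all $l\le c$.
\item[(c)] If $u(y_l)=(r-1)e<0$ for all $l$, then $u(z_l)=(\frac r{r-1})^{c-l}e$. In particular $u(\beta)=\rho e$.
\end{itemize}

Put $t=z_1=\beta-g$, $\zeta_l=z_l/t$ and $\xi=wt^r$, so that
\begin{equation}\label{eq:t}
x_0=\xi t^{-r},\qquad x_l=\xi\bigl(\zeta_l^{\,r-1}t^{-1}+\zeta_{l+1}^{\,r}\bigr).
\end{equation}
Let $\kappa_g$ be the field generated by the following $k-1$ elements: $\xi,\zeta_2,\dots,\zeta_c$, and the $w_{g'}$ and $z_{g',l}$ with $g'\ne g$ and $2\le l\le c$. Then $K=\kappa_g(t)$. We let $v_g$ be the $t$-adic valuation. The two fibrations mentioned in the introduction correspond to the subfields
\[
A_g=\Qb(\xi,\zeta_2,\dots,\zeta_c),\qquad B_g=\Qb(x_0/x_1^r,\ x_2/x_1,\dots,x_c/x_1).
\]

\begin{lemma}\label{lem:types}
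Let $C_g$ be $A_g$ or $B_g$, let $u$ be a valuation trivial on $C_g$, and put $e=-u(w_g)/r$.
\begin{enumerate}
\item If $e>0$, then $u(\beta-g)=e$ and $\xi,\zeta_2,\dots,\zeta_c$ are units. The field generated by their residues contains the image of $C_g$.
\item If $e=0$, then the $z_{g,l}$ are integral. The field generated by their residues and that of $w_g$ contains the image of $C_g$.
\item If $e<0$, then $u(\beta)=e$ when $C_g=A_g$, and $u(\beta)=\rho e$ when $C_g=B_g$.
\end{enumerate}
If $e\le0$, then all $x_{g,l}$ are integral. If $C_g=B_g$, then $u(x_{g,1})=-e$.
\end{lemma}

\begin{proof}
If $C_g=A_g$, then $u(t)=e$ and everything follows from \eqref{eq:t}. If $C_g=B_g$, then $u(x_l)=-e$ and $u(y_l)=(r-1)e$ for $l\ge1$. Apply (b), the integrality of the $z_l$, and (c) in the three cases. In case (1), \eqref{eq:t} shows that $x_0/x_1^r$ and $x_l/x_1$ have the same residues as $\xi^{1-r}$ and $\zeta_l^{\,r-1}$.
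\end{proof}

\begin{lemma}\label{lem:curve}
Choose $C_g\in\{A_g,B_g\}$ for each $g$, and let $C$ be the compositum. Then $K$ has transcendence degree one over $C$ and is finite over $C(\beta)$. The places of $K/C$ at which some $x_{g,l}$ has a pole are exactly $v_1,\dots,v_r$.
\end{lemma}

\begin{proof}
By \eqref{eq:t}, the $c$ generators of $C_g$ are $v_g$-units with algebraically independent residues. So $v_g$ is trivial on $C_g$, and $\beta$ and $w_g$ are transcendental over $C_g$. The field $\Qb(z_{g,1},\dots,z_{g,c},w_g)$ has transcendence degree $c+1$, so it is algebraic over both $C_g(\beta)$ and $C_g(w_g)$. Thus $K$ is finite over $C(\beta)$. It follows that $C$ has transcendence degree $rc=k-1$, and that each $w_g$ is transcendental over $C$.

Let $u$ be a place of $K/C$ at which $x_{g,l}$ has a pole. Then $g$ falls under case (1) of Lemma~\ref{lem:types}, so $\beta$ has residue $g$. Hence each $g'\ne g$ falls under case (2). The $k-1$ generators of $\kappa_g$ are therefore integral at $u$, and their residues generate a field containing the image of $C$. So these residues are algebraically independent, $u$ is trivial on $\kappa_g$, and $u$ is a multiple of $v_g$. Each $v_g$ occurs, because $w_g$ has a pole.
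\end{proof}

\begin{prop}\label{prop:I}
The ring $R$ satisfies {\rm(I$_{\eps_0}$)}.
\end{prop}

\begin{proof}
Fix $s$. Take $C_s=A_s$ and $C_g=B_g$ for $g\ne s$, and let $d_g$ be the degree of the place $v_g$ of $K/C$. We compute the degree of $\beta$ in two ways. A zero of $\beta-s$ is a pole of $w_s$, so the zero divisor of $\beta-s$ is $v_s$, and $\deg\beta=d_s$. For $g\ne s$ the polar divisor of $x_{g,1}$ is $v_g$. By Lemma~\ref{lem:types}, the polar divisor of $\beta$ is $\rho$ times the zero divisor of $x_{g,1}$. Thus $d_s=\deg\beta=\rho d_g$.

A nonzero $f\in R$ has no poles on this curve outside $v_1,\dots,v_r$. The product formula gives $\rho\,v_s(f)+\sum_{g\ne s}v_g(f)\le0$, so $\rho\,v_s(f)\le(r-1)M(f)$.
\end{proof}

\begin{prop}\label{prop:II}
The ring $R$ satisfies {\rm(II)}.
\end{prop}

\begin{proof}
Let $0\ne f\in R$, and put $M=M(f)$, a nonnegative integer. Fix $g$ and let $F_g$ be the compositum of the $B_{g'}$ with $g'\ne g$. We first prove (II) for valuations trivial on $F_g$.

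The field $K$ is finite over $F_g(x_0,\dots,x_c)$, where $x_l=x_{g,l}$. Counting transcendence degrees, we see that the $x_l$ are independent over $F_g$. Let $T$ be the integral closure of $F_g[x_0,\dots,x_c]$ in $K$. Choose $a$ with $x_0^a\beta\in T$, and put
\[
\psi=\prod_{g'\ne g}x_0^a(\beta-g')\in T.
\]
We claim that $\psi^Mf\in T$. Let $u$ be the valuation of a height one prime of $T$ with $u(f)<0$. Then some $g'\ne g$ falls under case (1) of Lemma~\ref{lem:types}. So $\beta$ has residue $g'$, and every index other than $g$ and $g'$ falls under case (2). If $u(x_0)>0$, the prime lies over $(x_0)$. Then $x_1,\dots,x_c$ are units and (c) gives $u(\beta)<0$, which is false. So $w_g=x_0$ is a unit and the $z_{g,l}$ are integral. The $k-1$ generators of $\kappa_{g'}$ are thus integral, and their residues generate a field containing the image of $F_g[x_0,\dots,x_c]$. This image has transcendence degree $k-1$. As before, $u=v_{g'}$. Since $v_{g'}(\psi)=1$, the claim follows.

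Give $x_0$ weight $r$ and the other $x_l$ weight $1$. The negative of the weighted degree is a valuation of $F_g(x_0,\dots,x_c)$ which is trivial on $F_gB_g$. By Lemma~\ref{lem:curve}, its only extension to $K$ is $v_g$. So the coefficients of the characteristic polynomial of $\psi^Mf$ are polynomials over $F_g$ of degree $O(M)$. If $u$ is trivial on $F_g$, this gives $u(\psi^Mf)\ge-O(M)$ and hence $u(f)\ge-O(M)$.

Now take $C_g=B_g$ for all $g$. Then $C(\beta)$ is the function field of $\Omega=\mP^1\times(\mP^c)^r$, where the $g$-th factor $\mP^c$ has function field $B_g$. Let $W$ be the normalization of $\Omega$ in $K$. The poles of $f$ on $W$ lie among the finitely many prime divisors $\Gamma$ at which some $x_{g,l}$ has a pole. For such $\Gamma$, the valuation $\ord_\Gamma$ is nontrivial on $B_g(\beta)$, since $x_{g,l}$ is algebraic over this field. So the image of $\Gamma$ in $\Omega$ is pulled back from a divisor in the product of $\mP^1$ and the $g$-th factor. Hence $\ord_\Gamma$ is trivial on $F_g$. By the first part, $\dv f\ge-M\Theta$ for a Cartier divisor $\Theta\ge0$ on $W$ independent of $f$. We may take $C_u=u(\Theta)$.
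\end{proof}

\subsection*{Many pencils}
Choose general affine-linear forms $\ell_{g,i,j}$ in $x_{g,1},\dots,x_{g,c}$, for $1\le g,j\le r$ and $1\le i\le c$, and put
\[
P_{g,i}(T)=T^r+\sum_{j=1}^r\ell_{g,i,j}T^{r-j}+x_{g,0}.
\]
Let $f_1,\dots,f_q$ be the roots of these $rc$ polynomials, and let $K'=K(f_1,\dots,f_q)$. Each $x_{g,l}$ is an affine-linear combination of the coefficients of the $P_{g,i}$. So $R$ and $\Qb[f_1,\dots,f_q]$ have the same integral closure $R'$ in $K'$.

\begin{lemma}\label{lem:overlap}
At any valuation $u$ of $K'$, at most $3rc$ of the $f_i$ have a pole.
\end{lemma}

\begin{proof}
Write $|\cdot|=\exp(-u)$ and $\gamma_g=\max(1,|x_{g,1}|,\dots,|x_{g,c}|)$. If $|x_{g,0}|>\gamma_g$, then $|\beta-g|<1$ by (a). This happens for at most one $g$, which accounts for at most $rc$ roots.

Suppose that $|x_{g,0}|\le\gamma_g$. Then all coefficients of the $P_{g,i}$ have absolute value at most $\gamma_g$. Any $c+1$ of the forms $\ell_{g,i,j}$ span the space of affine-linear forms, so at most $c$ of them have absolute value less than $\gamma_g$. Say $n_i$ of these occur in $P_{g,i}$. For a monic polynomial $\sum a_jT^{r-j}$, the number of roots of absolute value greater than $1$ is the least $j$ at which $|a_j|$ is maximal. For $P_{g,i}$ this number is at most $n_i+1$. So $g$ accounts for at most $2c$ roots.
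\end{proof}

\begin{lemma}\label{lem:inert}
We have $[K':K]=(r!)^{rc}$, and each $v_s$ has a unique extension to $K'$, which is unramified. The ring $R'$ satisfies {\rm(I$_{\eps_0}$)} and {\rm(II)}.
\end{lemma}

\begin{proof}
Fix $s$. By \eqref{eq:t}, the reduction of $t^rP_{s,i}(T/t)$ at $v_s$ is
\[
T^r+\xi(\lambda_iT^{r-1}+1),
\]
where $\lambda_i$ is a general linear combination of $1,\zeta_2^{\,r-1},\dots,\zeta_c^{\,r-1}$. For $g\ne s$, the reduction of $P_{g,i}$ has the form $G_{g,i}(T)+w_gH_{g,i}(T)$. Here $G_{g,i}$ is a general monic polynomial of degree $r$ with constant coefficients, and $H_{g,i}$ has degree $r-1$ and does not involve $w_g$. For the first two assertions it suffices to show that these reductions have joint splitting field of degree $(r!)^{rc}$ over $\kappa_s$.

We may check this after specializing the $\zeta_l$ and the $z_{g,l}$ with $l\ge2$ to nonzero constants. The $\lambda_i$ and $H_{g,i}$ are then general and independent. Each polynomial defines a cover of degree $r$ of the $\xi$-line or of a $w_g$-line by the $T$-line. This cover is unramified over $\infty$, and its monodromy around each branch point in $\mG$ is a transposition. This is standard for the general pencils. For the trinomials, the nonzero critical points are the $r-1$ simple roots of $\lambda_iT^{r-1}=-r$, with the distinct critical values $\xi=-rT/((r-1)\lambda_i)$. So each monodromy group is transitive and generated by transpositions, and hence is the full symmetric group $S_r$.

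For different $i$ the branch points in $\mG$ are distinct, as one sees by scaling $\lambda_i$ or $H_{g,i}$. Different $g$ involve different variables. Thus the joint group contains, for each factor, a transposition acting trivially in all other factors. Since it also surjects onto each factor, it is $S_r^{\,rc}$.

Let $0\ne f\in R'$ have characteristic polynomial $\sum_{j=0}^da_jT^{d-j}$ over $K$. Then $a_j\in R$. Uniqueness of the extension gives $v_s(a_j)\ge jv_s(f)$, with equality for $j=d$. Property (I$_{\eps_0}$) for $a_d$ gives it for $f$, and (II) for the $a_j$ gives it for $f$.
\end{proof}

Let $Z^\circ\subset\Spec\Qb[\beta,z_{g,l},w_g^{\pm1}]\times\mA^q$ be the scheme of ordered factorizations of the $P_{g,i}$. It is finite and flat over the first factor. It is smooth because the constant terms of the $\ell_{g,i,j}$ are general, and it is irreducible with function field $K'$ by Lemma~\ref{lem:inert}. Choose a smooth projective compactification $Z$ of $Z^\circ$ on which each $f_i$ is a morphism to $\mP^1$ and each $v_s$ is the order along a prime divisor $E_s$. Let $\Delta_i$ be the polar divisor of $f_i$, and put $U_0=Z\setminus\bigcup\Delta_i$. Then $\cO(U_0)=R'$. The $\Delta_i$ are base point free, have overlap at most $3rc$, and have big sum.

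\begin{lemma}\label{lem:pi1}
The variety $U_0$ is simply connected.
\end{lemma}

\begin{proof}
A fiber of $\beta\colon Z^\circ\to\mA^1$ is a product of $r$ finite covers of $\mA^{c-1}\times\mG$. Each is built from $\mA^{c-1}\times\mG$ in $c$ rounds. In a round, we multiply by $\mA^r$ and impose, one at a time, the $r$ equations between the elementary symmetric functions and the coefficients of $P_{g,i}$. Each equation is the preimage of a general hyperplane under a map $(x_{g,1},\dots,x_{g,c},\theta)$ to $\mA^{c+1}$, for some function $\theta$. Since $(x_{g,0},\dots,x_{g,c})$ is quasi-finite on $\mA^{c-1}\times\mG$, this map has fibers of dimension at most $r+1$. Its source has dimension at least $c+1\ge r+4$. By Theorem~\ref{thm:GM}, a general fiber of $\beta$ is connected, and $(w_1,\dots,w_r)$ identifies its fundamental group with $\pi_1(\mG^r)=\mZ^r$.

When the other coordinates are fixed and $w_g\to0$, the polynomial $P_{g,i}$ tends to the separable polynomial $G_{g,i}$. So every fiber of $\beta$ has a smooth point. For a morphism of smooth varieties with this property and with connected general fiber, the sequence $\pi_1(\text{general fiber})\to\pi_1(\text{source})\to\pi_1(\text{target})$ is exact \cite[Lemma 1.5]{Nor83}. Hence $\pi_1(Z^\circ)\cong\pi_1(\mG^r)$.

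Separability of the $G_{g,i}$ also shows that a small punctured disc in the $w_g$-line, with the other coordinates general, lifts to $Z^\circ$. The $f_i$ are bounded on the lift, so it extends to a disc in $U_0$. The boundaries of these $r$ discs generate the abelian group $\pi_1(Z^\circ)$, which surjects onto $\pi_1(U_0)$.
\end{proof}

\subsection*{From pencils to ample divisors}
Adding fixed ample divisors to the $\Delta_i$ would destroy (I$_\eps$). We add instead, on a finite cover, divisors with very negative normal bundle.

\begin{prop}\label{prop:ample}
There are a smooth projective variety $Y$ of dimension $k$ and ample effective divisors $D_1,\dots,D_q$ of overlap at most $4k$ such that $Y\setminus\bigcup D_i$ is simply connected and $(Y,\sum D_i)$ has a virtual integral point.
\end{prop}

\begin{proof}
\emph{Step 1: the cover.} Fix a very ample divisor $H$ on $Z$, put $e=k+1$, and let $\nu$ be a large integer. Let
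\[
\mP_i=\mP\bigl(\cO(\nu\Delta_i)\oplus\cO(H)^{\oplus k}\bigr)\longrightarrow Z
\]
be the bundle of rank one quotients, with tautological class $\tau_i$. We omit pullback signs for classes from $Z$. The class $\tau_i$ is base point free, and $\tau_i+H$ is very ample. The class $\tau_i-H$ has no base points outside a section $\Sigma_i$ of $\mP_i\to Z$. The divisor $\mP(\cO(H)^{\oplus k})=Z\times\mP^{k-1}$ has class $\tau_i-\nu\Delta_i$, and its complement is a vector bundle over $Z$. On this divisor $\tau_i=H+\eta$, where $\eta$ is the hyperplane class of $\mP^{k-1}$.

Let $Y_i\subset\mP_i$ be the intersection of $k$ general members of $|e(\tau_i+H)|$. Containing a given positive-dimensional subvariety of $\mP^k$ imposes at least $e+1>\dim Z$ conditions on forms of degree $e$. So $Y_i\to Z$ is finite and flat, of degree $e^k$. Also $Y_i\cap\Sigma_i$ is finite. Hence $\tau_i\cdot\Gamma\ge H\cdot\Gamma>0$ for each curve $\Gamma\subset Y_i$, and $\tau_i$ is ample on $Y_i$.

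Choose the $Y_i$ one after another, and let
\[
\pi\colon Y=Y_1\times_Z\dots\times_ZY_q\longrightarrow Z,\qquad d=\deg\pi=e^{kq}.
\]
Let $N_i\subset Y$ be the preimage of $Z\times\mP^{k-1}\subset\mP_i$, and put
\[
D_i=N_i+\nu\pi^*\Delta_i,\qquad U=Y\setminus\textstyle\bigcup D_i.
\]
The divisor $D_i$ has class $\tau_i$, so it is ample. At each stage we cut by a general hyperplane under a finite map to projective space. By Bertini's theorem, $Y$ and the $N_i$ are smooth and irreducible, and the $\pi^{-1}(E_s)$ are irreducible. In particular each $v_s$ extends uniquely to $\Qb(Y)$. By Theorem~\ref{thm:GM} and Lemma~\ref{lem:pi1}, $\pi_1(U)=\pi_1(U_0)=1$.

A general $\pi(N_i)$ avoids any given point of $Z$. So we may assume that no $\pi(N_i)$ lies in $\bigcup_j\Delta_j$, and that any $k+1$ of them have empty intersection. The $D_i$ then have overlap at most $3rc+k\le4k$. Finally, pushing forward $(e(2H+\eta))^k$ from $Z\times\mP^{k-1}$ gives
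\begin{equation}\label{eq:push}
\pi_*N_i\sim2kdH,\qquad\pi_*(N_i\cdot N_j)=d\,(2kH)^2\quad(i\ne j).
\end{equation}

\emph{Step 2: estimates for a function.} From now on $C$ denotes various constants independent of $\nu$ and $f$. Fix a positive multiple $B$ of $\sum\Delta_i$ such that $B-2kdH$ is equivalent to an effective divisor. By \eqref{eq:push}, there are nonzero $\varphi_i\in H^0(Z,B)\subset R'$ with $\dv\varphi_i\ge\pi_*N_i$ on $U_0$. The space $H^0(Z,B)$ does not depend on $\nu$. So $|u(\varphi_i)|\le C$ when $u$ is the order along a component of $B$, and in particular when $u=v_s$.

Let $0\ne f\in\cO(U)$. Put
\[
\mu_i=\max(0,-\ord_{N_i}f),\qquad\mu=\sum\mu_i,\qquad\varphi=\prod\varphi_i^{\mu_i},\qquad M^+=\max(0,M(f)).
\]
Let $a_j$ be the coefficients of the characteristic polynomial of $f$ over $K'$. Their poles on $U_0$ are bounded by $\sum\mu_i\pi_*N_i$, so $a_j\varphi\in R'$. As before, $v_s(a_j)\ge jv_s(f)$, with equality for $j=d$. Applying (I$_{\eps_0}$) to $a_d\varphi$ gives
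\begin{equation}\label{eq:almost}
v_s(f)\le\eps_0M(f)+C\mu.
\end{equation}
Applying (II) to the $a_j\varphi$ shows that the $a_j$ have poles of order at most $C(M^++\mu)$ along the components of $B$. The same then holds for $f$, in the sense that
\[
\dv f+\sum_j\mu_jN_j+C(M^++\mu)\pi^*B\ge0.
\]

\emph{Step 3: poles along the $N_i$ are small.} If $\mu_i>0$, the last divisor does not contain $N_i$. So it has nonnegative intersection with $N_i\cdot H^{k-2}$. By \eqref{eq:push}, the numbers $N_j\cdot N_i\cdot H^{k-2}$ for $j\ne i$ and $B\cdot N_i\cdot H^{k-2}$ do not depend on $\nu$. Nor does $\tau_i\cdot N_i\cdot H^{k-2}$, since $\tau_i=H+\eta$ on $Z\times\mP^{k-1}$. On the other hand,
\[
N_i^2\cdot H^{k-2}=\tau_i\cdot N_i\cdot H^{k-2}-2kd\nu\,\Delta_i\cdot H^{k-1}\le C-\nu.
\]
Therefore $\nu\mu_i\le C(M^++\mu)$ for all $i$. Summing over $i$, we get $\mu\le CM^+/\nu$ once $\nu$ is large.

If $M(f)<0$, then $\mu=0$, and \eqref{eq:almost} gives $-M(f)\le\eps_0M(f)$, which is absurd. So $M^+=M(f)$, and \eqref{eq:almost} says that $\cO(U)$ satisfies (I$_\eps$) with $\eps=\eps_0+C/\nu$. By \eqref{eq:eps}, Proposition~\ref{prop:criterion} applies for large $\nu$.
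\end{proof}

It remains to embed $Y$ in a variety on which the divisors are in general position.

\begin{theorem}[$\Rightarrow$ Theorem~\ref{thmA}]\label{thm:embed}
For every $n\ge5k$, the variety $Y$ of Proposition~\ref{prop:ample} embeds in a smooth projective variety $X$ of dimension $n$ carrying $q$ ample effective divisors in general position whose restrictions to $Y$ are positive multiples of $D_1,\dots,D_q$.
\end{theorem}

\begin{proof}
For large $b$ the divisors $L_i=bD_i-\sum_jD_j$ are very ample. They embed $Y$ in a product $P$ of $q$ projective spaces with $\dim P\ge n$. We have
\[
(b-q)L_i+\sum_jL_j=b(b-q)D_i,
\]
so a multiple of $D_i$ is the restriction of an ample class on $P$. By Serre's theorems, a further multiple is cut out on $Y$ by an ample divisor $D_i'$ of $P$, and such divisors have no base points outside $Y$. Choose the $D'_i$ generally.

Let $X$ be the intersection of $\dim P-n$ general hypersurfaces of large degree containing $Y$. Since $Y$ is smooth and $n\ge2k$, the variety $X$ is smooth \cite[Theorem 7]{KA79}. It is connected because it is an intersection of ample divisors. On $X\setminus Y$ any $j\le n+1$ of the $D_i'$ meet in dimension at most $n-j$, since all choices are general. On $Y$ their intersection is empty if $j>4k$, and has dimension less than $k\le n-j$ otherwise.
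\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Given $n$, take the largest $r$ with $5k\le n$ and apply Theorem~\ref{thm:embed}. All the data are defined over some number field. As $n\to\infty$ we have $k\sim5r^2\log r\sim n/5$. Hence $r^2\sim2n/(25\log n)$, and
\[
q=r(k-1)\sim\frac{\sqrt2}{25}\cdot\frac{n^{3/2}}{\sqrt{\log n}}.
\]
Since $\sqrt2/25>1/20$, the theorem follows.
\end{proof}

\section{\bf Proof of Theorem~\ref{thmB} and Theorem~\ref{thmC}}\label{sec:BC}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $(h;v_1,\dots,v_r)$ be a virtual integral point and put $\delta=m/q$. For $L=\sum\omega_iD_i$, consider the function
\[
\frac{\prod_i\omega_i^{2/q}}{h(L)\,(L^k)^{1/k}}
\]
of the weights $\omega_i\ge0$. It is homogeneous of degree zero and vanishes on the boundary of the simplex. At a maximum,
\[
\frac{\omega_ih(D_i)}{h(L)}+\frac{\omega_iD_i\cdot L^{k-1}}{L^k}=\frac2q
\]
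for all $i$. Both terms are positive, so both are less than $2/q$, and this persists for nearby rational weights. After replacing the $D_i$ by multiples and rescaling the virtual point, we may assume that $L=\sum D_i$ and $h(L)=1$. Writing $D_I=\sum_{i\in I}D_i$, we then have
\begin{equation}\label{eq:weights}
h(D_I)\le2\delta,\qquad D_I\cdot L^{k-1}\le2\delta L^k\qquad\text{whenever }|I|\le m.
\end{equation}

Let $\sigma_i$ be the section defining $D_i$. Any $m+1$ of the $\sigma_i$ have no common zero, so their Koszul complex is exact. Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz04} now gives an integer $a_0$ with the following property. If all $a_i\ge0$, and $a_i\ge a_0$ for $i$ in a set $J$ of size $m+1$, then $H^0(\sum a_iD_i)$ is spanned by multiples of the $\sigma_i$ with $i\in J$. By induction, $H^0(NL)$ has a basis $\mathcal B$ in which each element $\sigma$ is divisible by $\prod_{i\notin I(\sigma)}\sigma_i^{N-a_0}$ for a set $I(\sigma)$ of size at most $m$.

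Put $\lambda_s=v_s(L)$, and let $e_s$ be the average of $v_s(D_{I(\sigma)})$ over $\sigma\in\mathcal B$. By (V2) and \eqref{eq:weights},
\begin{equation}\label{eq:sums}
\sum_s\lambda_s=1,\qquad\sum_se_s\le2\delta.
\end{equation}
Fix $s$ with $\lambda_s>0$. Let $\Phi(u)$ be the dimension of $\{\sigma\in H^0(NL):v_s(\sigma)\ge Nu\}$ divided by $h^0(NL)$. For $\sigma\in\mathcal B$ we have
\[
v_s(\sigma)/N\ge(1-a_0/N)\lambda_s-v_s(D_{I(\sigma)}).
\]
Put $u_0=\max\bigl(0,(1-a_0/N)\lambda_s-2e_s\bigr)$. By Markov's inequality and by averaging, as $N\to\infty$,
\[
\Phi(u_0)\ge\frac12,\qquad\int_0^{u_0}\Phi\ge u_0-e_s-o(1)\ge\lambda_s-3e_s-o(1).
\]

The set $I=\{i:v_s(D_i)>0\}$ has at most $m$ elements, and $v_s(D_I)=\lambda_s$. Fix $b$ with $bD_I$ very ample. For $0\le t\le1/(4k\delta)$, take $j=\lceil tN/b\rceil$ general members of $|bD_I|$. None of them contains the center of $v_s$. Vanishing on one of them imposes $h^0(NL)-h^0(NL-bD_I)$ conditions on $H^0(NL)$. By \eqref{eq:weights}, vanishing on all of them imposes at most $(2k\delta t+o(1))h^0(NL)$ conditions. If a section vanishes on all of them, we may divide it by their equations and multiply it by $\prod_{i\in I}\sigma_i^{bj}$. This injective operation raises $v_s$ by at least $tN\lambda_s$. Hence
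\[
\Phi(u_0+t\lambda_s)\ge\tfrac12-2k\delta t-o(1).
\]
The average of $v_s/N$ over a basis adapted to $v_s$ is therefore
\[
\int_0^\infty\Phi\ge\lambda_s-3e_s+\frac{\lambda_s}{16k\delta}-o(1).
\]
This bound is trivially true when $\lambda_s=0$. Summing over $s$ and using (V3) and \eqref{eq:sums}, we get $1\ge1-6\delta+1/(16k\delta)$. So $q\le m\sqrt{96k}<10m\sqrt k$.

For the last assertion, suppose that an $n$-fold has an infinite set of integral points. Let $Y$ be the normalization of a positive-dimensional component of its Zariski closure. The $D_i$ pull back to ample divisors of overlap at most $n$ on $Y$. Proposition~\ref{prop:dense} gives a virtual integral point, so $q<10n\sqrt{\dim Y}\le10n^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $S\subset X$ be a general complete intersection surface, with $S=X$ if $\dim X=2$. Since $D$ is normal, $D\cap S$ is a smooth curve. The surface $S'=\varphi^{-1}(S)$ is normal and irreducible, and it is branched over $S$ only along $D\cap S$. Near this curve the cover is locally of the form $(x,y)\mapsto(x^a,y)$. So the reduced preimage of $D\cap S$ is smooth. It supports an ample divisor, so it is connected, and hence irreducible. As $S$ is general, $E=\varphi^{-1}(D)$ is irreducible.

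A nonzero regular function $f$ on $X'\setminus E$ is either constant or has a pole along $E$. So $\ord_Ef\le0$, and Proposition~\ref{prop:criterion} applies with $r=1$ and $\eps=0$.
\end{proof}

\begin{remark}
For $r=20$, Theorem~\ref{thm:embed} gives $q=120400$ divisors in dimension $n=30105$, which is already about twice Levin's bound. We do not know the least dimension in which the method fails for $2n+1$ divisors. We have not closed the gap of order $\sqrt{\log n}$ between Theorems~\ref{thmA} and~\ref{thmB}. Nor do we address the companion conjecture that $n+2$ ample divisors force degeneracy on $X$ itself.
\end{remark}

\begin{remark}
Theorem~\ref{thmA} is not a counterexample to Levin's conjecture. It concerns exactly those arguments that derive a contradiction from (V1)--(V3). A virtual integral point need not come from actual points: Theorem~\ref{thmC} applies to a smooth ample divisor on an abelian surface, where Faltings \cite{Fal91} proved finiteness. However, that theorem and its extension to semiabelian varieties need a nonconstant map to a semiabelian variety, and methods based on Galois representations need a local system with infinite monodromy. The simply connected variety $Y\setminus D$ of Theorem~\ref{thmA} has neither.
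\end{remark}

\end{document}
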